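\documentclass{article}
\usepackage{a4wide,amsthm,amssymb,amsmath}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\sdim}{sdim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\allowdisplaybreaks

\begin{document}
\title{The affine Yangian and the triality for corner vertex algebras}
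\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
By using the affine Yangian of $\gl(1)$ and an interpolation of hook-type $W$-superalgebras in the superdimension, we prove the Gaiotto--Rap\v{c}\'ak triality conjecture for the corner vertex algebras $Y_{N_1,N_2,N_3}$ of type $A$, for arbitrary labels and at every irrational level. The conjecture was known when one label is zero and the level is generic. We also show that $Y_{N_1,N_2,N_3}$ has a basis indexed by plane partitions with a pit, and we determine all of its ideals. As a consequence, the coproduct for the affine Yangian gives a parabolic induction for corner vertex algebras, and in particular a realization by $N_1+N_2+N_3$ free bosons, as predicted by Proch\'azka and Rap\v{c}\'ak.
\end{abstract}
\textbf{keyword}: Yangian, $W$-algebra, coset, triality, coproduct

\section{Introduction}

Affine Yangians govern many $W$-algebras of type $A$. Schiffmann--Vasserot \cite{SV} and Maulik--Okounkov \cite{MO} related the affine Yangian of $\gl(1)$ to principal $W$-algebras in their proofs of the AGT conjecture. Kodera--Ueda \cite{KU} and Ueda \cite{U} related the affine Yangian of $\mathfrak{sl}(n)$ to rectangular and non-rectangular $W$-algebras, in such a way that the coproduct corresponds to Genra's parabolic induction \cite{Ge}.

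The affine Yangian of $\gl(1)$ depends symmetrically on three parameters
\begin{equation*}
h=(h_1,h_2,h_3),\qquad h_1+h_2+h_3=0,
\end{equation*}
whereas a principal $W$-algebra singles out one of them. Gaiotto and Rap\v{c}\'ak \cite{GR} introduced a family of vertex algebras in which the symmetry should be restored. Let $N=(N_1,N_2,N_3)\in\Z_{\geq0}^3$ and $\Psi=-h_2/h_1$. If $N_3>N_2$, the \emph{corner vertex algebra} $Y_N[h]$, denoted by $Y_{N_1,N_2,N_3}[\Psi]$ in \cite{GR}, is the commutant of $\widehat{\gl}(N_2|N_1)$ in the $W$-superalgebra
\begin{equation*}
\cW^{\Psi-N_3+N_1}(\gl(N_3|N_1),f),\qquad f\text{ of type }(N_3-N_2,1^{N_2}\,|\,1^{N_1}).
\end{equation*}
The other cases are recalled in Section 2. Their triality conjecture says that $Y_N[h]$ does not change when $N$ and $h$ are permuted simultaneously.

When two labels vanish, this is the Feigin--Frenkel duality \cite{FF} together with the coset realization of principal $W$-algebras \cite{ACL}. Creutzig and Linshaw \cite{CL} proved the conjecture for generic $\Psi$ when one label vanishes. In that case $Y_N[h]$ is simple. Up to a Heisenberg factor it is the simple quotient of the universal $\cW_\infty$-algebra \cite{Li}, so it is determined by two numbers. This argument does not apply when all labels are positive. The commutant is then taken with respect to a Lie superalgebra whose tensor representations are not completely reducible, the algebra $Y_N[h]$ is not simple, and the two numbers are the same for $N$ and $N+(1,1,1)$.

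In this article, we prove the conjecture for all labels. We say that $h$ is \emph{irrational} if $h_1$ and $h_2$ are linearly independent over $\Q$, that is, $\Psi\in\C\setminus\Q$.

\begin{Theorem}\label{A}
Let $h$ be irrational. For all $N\in\Z_{\geq0}^3$ and $s\in S_3$, there exists an isomorphism of conformal vertex algebras
\begin{equation*}
Y_N[h]\cong Y_{sN}[sh].
\end{equation*}
\end{Theorem}

We obtain it together with the following structure theorem. We call an element of $\Z_{\geq0}^3$ a \emph{box}. A \emph{plane partition} is a finite set of boxes which is closed under decreasing the coordinates.

\begin{Theorem}\label{B}
Let $h$ be irrational.
\begin{enumerate}
\item The algebra $Y_N[h]$ is generated by fields $J,T,W$ of weights $1,2,3$. It has a basis indexed by the plane partitions not containing the box $N$, in which the Cartan subalgebra of the affine Yangian is diagonal.
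\item The proper ideals of $Y_N[h]$ form a chain. The corresponding quotients are $Y_{N-(j,j,j)}[h]$ for $0\leq j\leq\min_iN_i$.
\end{enumerate}
\end{Theorem}

The third theorem is a counterpart of the results of \cite{KU,U} for these cosets.

\begin{Theorem}\label{C}
Let $h$ be irrational. The coproduct formulas \eqref{cop} define injective and coassociative homomorphisms
\begin{equation*}
\Delta\colon Y_{N'+N''}[h]\to Y_{N'}[h]\otimes Y_{N''}[h].
\end{equation*}
In particular, $Y_N[h]$ embeds into a tensor product of Heisenberg vertex algebras, with $N_i$ factors of level $-h_i/h_1h_2h_3$ for $i=1,2,3$, taken in any order.
\end{Theorem}

The character in Theorem~\ref{B} and the free field realization in Theorem~\ref{C} were predicted by Proch\'azka and Rap\v{c}\'ak \cite{PR1,PR2}. Plane partitions with a pit had been related to free field $W$-algebras in \cite{BFM}, following \cite{FJMM}. The geometric action on spiked instantons in \cite{RSYZ} is also expressed by tensor products of Fock modules. Theorem~\ref{C} identifies the vertex algebra produced by the iterated coproduct with the coset of \cite{GR}.

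Let us explain the proof. We use Deligne's category \cite{De} to make $t=N_2-N_1$ a variable; continuation of cosets in the rank is familiar in physics \cite{GG,EP}. The Lie algebra case of the theorem of \cite{CL} identifies the generic fiber of the resulting family. The problem is to control the fibers at integers $t$. After checking that a certain field of weight three has no pole there, we let the affine Yangian act on the family. The product of the matrix entries which add and remove a pit has a \emph{simple} zero, and the ideals coming from super invariant theory force the second entry to vanish. Hence the first entry is invertible, and this characterizes the family in a way that is symmetric in $h$. We do not treat rational levels or the orthosymplectic corner algebras.

\section{Corner vertex algebras}

For a vector $v$ of weight $d$ in a vertex algebra, we write $v_n=v_{(n+d-1)}$. The modes of a conformal vector $T$ are also denoted by $L_n$. We set
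\begin{gather*}
\sigma_2=h_1h_2+h_2h_3+h_3h_1,\qquad\sigma_3=h_1h_2h_3,\\
\chi(N)=N_1h_1+N_2h_2+N_3h_3,\qquad d(N)=(N_1+1)(N_2+1)(N_3+1).
\end{gather*}

For a superspace $U$, let $V_\Psi(\gl(U))$ be the universal affine vertex superalgebra with the form
\begin{equation*}
(y|y')=(\Psi-\sdim U)\str(yy')+\str(y)\str(y').
\end{equation*}
Let us take $V=\C^{a|b}$ and set $t=a-b$ and $\g=\gl(V)$. For $l\geq1$, let $A^l_\Psi(V)$ be the quantum Hamiltonian reduction \cite{KW} of $V_\Psi(\gl(\C^l\oplus V))$ by a principal nilpotent element $f$ of $\gl(\C^l)$, with the Dynkin grading. Let $A^0_\Psi(V)$ be the tensor product of $V_\Psi(\g)$, of $a$ $\beta\gamma$-systems and of $b$ $bc$-systems, where the free fields have weight $1/2$. For every $l\geq0$, the algebra $A^l_\Psi(V)$ contains $V_{\Psi-1}(\g)$, which is embedded diagonally if $l=0$.

\begin{Definition}[\cite{GR}]
If $N_3\geq N_2$, we define $Y_N[h]$ as the commutant of $V_{\Psi-1}(\g)$ in $A^l_\Psi(V)$, where
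\begin{equation}\label{dict}
l=N_3-N_2,\qquad V=\C^{N_2|N_1},\qquad\Psi=-h_2/h_1.
\end{equation}
If $N_3<N_2$, we exchange the indices $2$ and $3$ in both $N$ and $h$.
\end{Definition}

The BRST form of this definition gives the same algebra (Remark~\ref{BRST}). In the situation of \eqref{dict}, we set
\begin{equation}\label{x}
x=lh_3-th_1,\qquad\psi_0=-x/\sigma_3,
\end{equation}
so that $x=\chi(N)$. Let $I$ and $I_V$ be the currents of the identity matrices of $\gl(\C^l\oplus V)$ and of $\g\subset V_{\Psi-1}(\g)$. For $y\in\g$, we have $I_{(1)}y=\Psi\str y$ and $(I_V)_{(1)}y=(\Psi-1)\str y$. Moreover $I_{(1)}I=\Psi(l+t)$. Hence
\begin{equation*}
J=-h_2^{-1}I-h_3^{-1}I_V
\end{equation*}
belongs to $Y_N[h]$ and satisfies $J_{(1)}J=\psi_0$. Let $T$ be the conformal vector of $A^l_\Psi(V)$ minus the Sugawara vector of $V_{\Psi-1}(\g)$. It is a conformal vector of $Y_N[h]$, the field $J$ is primary, and $J_0=0$ on $Y_N[h]$.

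\section{An interpolation of corner vertex algebras}

In this section, we fix $l\geq0$ and regard $t$ and $\Psi$ as variables. Let $R$ be the localization of $\Q[t,\Psi]$ at the polynomials which have no zero on $\Sigma=\Z\times(\C\setminus\Q)$.

Let $\cD$ be Deligne's category over $R$ \cite{De}. It is the additive Karoubian rigid symmetric category freely generated by an object $X$ of dimension $t$. Morphisms between tensor products of $X$ and $X^*$ are linear combinations of permutations, evaluations and coevaluations, and a closed loop has the value $t$. A superspace $V$ and an irrational value of $\Psi$ give a tensor functor $X\mapsto V$, which we call \emph{specialization}. On the fiber of a fixed space of morphisms, it is an isomorphism onto the $\gl(V)$-equivariant maps once the even dimension of $V$ is large \cite{BR,Se}.

\begin{Lemma}\label{univ}
There exists a graded vertex algebra $\cA$, with weight spaces in $\cD$, which specializes to $A^l_\Psi(V)$ for all $V$. It has a graded direct summand
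\begin{equation*}
\cS\cong\Sym\Big(\bigoplus_{j\geq0}\partial^j(\mathbf{1}^{\oplus l}\oplus X\oplus X^*)\Big)
\end{equation*}
such that the action of the currents of $\g=X\otimes X^*$ gives an isomorphism $U(z^{-1}\g[z^{-1}])\otimes\cS\cong\cA$. Here the copies of $\mathbf 1$ have weights $1,\dots,l$, and $X$ and $X^*$ have weight $(l+1)/2$.
\end{Lemma}
\begin{proof}
For $l=0$, we take the free field factor as $\cS$. Let $l\geq1$. By the proof of Theorem 4.1 in \cite{KW}, the $W$-algebra is the degree zero cohomology of a complex $(C^-,d)$ in non-negative degrees. This complex is freely generated by currents, neutral fields and ghosts. Its operations are given by tensor contractions, so it is defined in the category of $\Z/2\Z$-graded objects of $\cD$.

Each weight space of $C^-$ has a finite filtration, which is split by PBW symmetrization. The associated graded complex is the symmetric algebra of a two-term complex given by $\ad f$, together with its derivatives. Since $f$ acts only on $\mathbf 1^{\oplus l}$, this two-term complex is the direct sum of a contractible complex and the centralizer $\g\oplus\mathbf 1^{\oplus l}\oplus X\oplus X^*$ of $f$.

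By the homological perturbation lemma, $C^-$ is therefore the direct sum in $\cD$ of a contractible complex and an object $\cA$ in degree zero, which is freely generated by lifts of this centralizer. Specialization preserves this decomposition. We define $\cS$ by the symmetrized products of the generators other than $\g$.
\end{proof}

Let us set $\cA^+=z^{-1}\g[z^{-1}]\cA$, so that $\cA=\cS\oplus\cA^+$. We denote the specializations by $A$, $S$ and $A^+$. The zero mode of the Sugawara vector is
\begin{equation*}
L_0^{\g}=\frac{\mathrm{Cas}}{2(\Psi-1)}+\Omega,\qquad\Omega=\frac1{\Psi-1}\sum_{m>0}\sum_i(y_i)_{-m}(y^i)_m,
\end{equation*}
where $\mathrm{Cas}=\sum_iy_iy^i$ is the Casimir element for the supertrace form. Note that $\Omega\cA\subset\cA^+$.

\begin{Lemma}\label{Omega}
Let $\Psi$ be irrational. Then $\Omega$ is invertible on $(A^+)^\g$, and $Y_N[h]$ is the kernel of $\Omega$ on $A^\g$.
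\end{Lemma}
\begin{proof}
The eigenvalues of $\mathrm{Cas}$ on tensor representations are integers. We filter $A$ by the degree $m$ in $U(z^{-1}\g[z^{-1}])$. Since $[L_0^\g,y_{-n}]=ny_{-n}$, the eigenvalues of $L_0^\g$ on the $m$-th graded piece lie in $m+\frac{1}{2(\Psi-1)}\Z$. They are nonzero for $m>0$. As $L_0^\g=\Omega$ on invariants, the first claim follows.

Clearly $\Omega$ kills $Y_N[h]$. Conversely, let $v\in A^\g$ satisfy $\Omega v=0$. We take the largest $m\geq0$ such that a product of positive modes of total degree $m$ sends $v$ to a nonzero vector $v'$. Then $L_0^\g v'=-mv'$ and $\Omega v'=0$. Thus $-2m(\Psi-1)$ is an eigenvalue of $\mathrm{Cas}$, which forces $m=0$.
\end{proof}

We define $\cC$ as the kernel of $\Omega$ on $\Hom_\cD(\mathbf 1,\cA)$. For a partition $\mu$, let $\mathbb S_\mu$ be the Schur functor.

\begin{Theorem}\label{family}
The $R$-module $\cC$ is a vertex algebra whose weight spaces are free, with character $\prod_{n\geq1}(1-q^n)^{-n}$. Let $\overline\cC$ be its fiber at a point $(t_0,\Psi)\in\Sigma$. For every box $M$ with $M_3-M_2=l$ and $M_2-M_1=t_0$, specialization gives a surjection
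\begin{equation*}
\overline\cC\to Y_M[h].
\end{equation*}
Its kernel $K_M$ has lowest weight $d(M)$, and $K_{M+(1,1,1)}\subset K_M$.
\end{Theorem}
\begin{proof}
Applying Lemma~\ref{Omega} to large $V$, we see that the determinant of $\Omega$ on each weight space of $\Hom(\mathbf 1,\cA^+)$ is a unit of $R$. Hence the projection $\cC\to\Hom(\mathbf 1,\cS)$ is an isomorphism. In the same way $Y_M[h]\cong S^\g$, and these isomorphisms commute with specialization. The products of elements of $\cC$ are killed by $\Omega$, since this holds at every point of the Zariski dense set $\Sigma$.

Let $E$ be the graded space with one basis vector in each weight $(l+1)/2+j$, $j\geq0$. Let $P$ be the polynomial ring in the $l$ scalar generators and their derivatives. The Cauchy formula gives
\begin{equation*}
\Hom(\mathbf 1,\cS)=R\otimes P\otimes\bigoplus_\mu\mathbb S_\mu E\otimes\mathbb S_\mu E=R\otimes P\otimes\Sym(E\otimes E).
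\end{equation*}
The last ring has $n$ generators of weight $n$, which gives the character. By \cite{BR,Se}, the module $\mathbb S_\mu\C^{a|b}$ is zero exactly when $\mu_{a+1}>b$, and the nonzero ones are simple and pairwise non-isomorphic. Thus the map to $S^\g$ is surjective, and its kernel is the sum of the terms with $\mu_{a+1}>b$. These kernels are nested as claimed. The lowest weight comes from $\mu=((b+1)^{a+1})$ and equals $(a+1)(b+1)(l+a+1)=d(M)$.
\end{proof}

\begin{Remark}\label{BRST}
Gaiotto and Rap\v{c}\'ak also use the relative BRST complex $(A\otimes V_{1-\Psi}(\g)\otimes\Lambda)^\g$, where $\Lambda$ is the Fock space of the nonzero ghost modes. The sum of the two Sugawara vectors and the ghost conformal vector is BRST exact \cite{KS}. Hence the cohomology is computed by the generalized kernel of its zero mode. By the eigenvalue computation in Lemma~\ref{Omega}, this kernel is $Y_N[h]\otimes|0\rangle\otimes|0\rangle$. So the cohomology is $Y_N[h]$, placed in degree zero.
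\end{Remark}

We will need some control of the weight three subspace. Let $G\in R$ be the determinant of the pairing $(v,v')\mapsto v_{(5)}v'$ on $\cC_3$. We set
\begin{equation*}
g_0=t^6(t+1)^3(t+2),\qquad g_1=t^3,\qquad g_2=t,\qquad g_l=1\quad(l\geq3).
\end{equation*}

\begin{Lemma}\label{Gram}
In the local ring at a point $(t_0,\Psi_0)\in\Sigma$, the element $G$ is a unit times $(t-t_0)^m$, where $m$ is at most the order of $g_l$ at $t_0$.
\end{Lemma}
\begin{proof}
Let $V=\C^a$ with $a\geq3$, and let $\Psi$ be irrational. Then $A$ is simple. This is standard for $l\leq1$, and for $l\geq2$ we use the simplicity of $W$-algebras of simply-laced Lie algebras at irrational levels (see \cite{CDN}). The invariant form of $A$ is thus non-degenerate on $A^\g$. Since $\Omega$ is self-adjoint there, the form is non-degenerate on $Y_N[h]$ by Lemma~\ref{Omega}. Decomposing into derivatives of quasi-primary vectors, we obtain $G(a,\Psi)\neq0$.

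Let $p\in\Q[t,\Psi]$ be an irreducible factor of the numerator of $G$. If $\deg_\Psi p\geq2$, Hilbert's irreducibility theorem gives an integer $a\geq3$ such that $p(a,\Psi)$ has an irrational root, a contradiction. If $p=p_1(t)\Psi+p_0(t)$ with $p_1\neq0$, then $p_0$ and $p_1$ are coprime, so $p(t_0,\Psi_0)\neq0$. Hence $t-t_0$ is the only factor which can vanish at our point.

To bound $m$, we use the free field limit of Section 3 in \cite{CL}. Put $\epsilon=\Psi^{-1/2}$. After the free generators are rescaled by powers of $\epsilon$, their OPEs are regular at $\epsilon=0$. In the limit, the only singular OPEs are non-degenerate scalar pairings of $\g$ with $\g$, of each scalar generator with itself, and of $X$ with $X^*$. This rescaling is performed on the complex $C^-$, so it applies to $\cA$, with structure constants in $\Q[t][[\epsilon]]$. The limiting pairings depend only on the action of $\mathfrak{sl}(2)$ on $\C^l$, and not on $t$.

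At $\epsilon=0$, the operator $\Omega$ is the degree operator of $U(z^{-1}\g[z^{-1}])$. Hence the rescaled $G$ lies in $\Q[t][[\epsilon]]$, and its constant term is the corresponding determinant for the free fields $\cS$. By Wick's theorem, the pairing on the summand indexed by $\mu$ is a non-degenerate pairing independent of $t$, multiplied by $\prod_{(i,j)\in\mu}(t+j-i)$. For $l=0$, the partitions $(1),(2),(3)$ contribute dimensions $3,2,1$ in weight three. For $l=1$, $l=2$ and $l\geq3$, the only possible nonempty partition is $(1)$, which contributes dimension $3$, $1$ and $0$, respectively. So the constant term is a nonzero constant multiple of $g_l$, and it is divisible by $(t-t_0)^m$.
\end{proof}

\section{The $\cW_{1+\infty}$-algebra and its coproduct}

Let us recall the vertex algebra $\cW(c,\lambda)$ over $\C[c,\lambda]$ constructed by Linshaw \cite{Li}. It is freely generated by a conformal vector $T^\perp$ of central charge $c$, a primary field $W^3$ with $W^3_{(5)}W^3=c/3$, and the fields $W^{j+1}=W^3_{(1)}W^j$ for $j\geq3$. It has an automorphism $W^j\mapsto(-1)^jW^j$. We regard $h_1,h_2,x$ as variables and set
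\begin{equation}\label{cl}
F=\C(h_1,h_2,x),\qquad c=\prod_{i=1}^3\Big(\frac x{h_i}-1\Big),\qquad\lambda^{-1}=\prod_{i=1}^3\Big(\frac x{h_i}-2\Big).
\end{equation}

\begin{Theorem}[Theorem 6.1 in \cite{CL}; \cite{Li} for $N_2=0$]\label{thmCL}
Let $N=(0,N_2,N_3)$ with $N_3\geq\max(N_2,3)$, and let $h$ be generic. Then $Y_N[h]$ is the tensor product of the Heisenberg algebra generated by $J$ and a quotient of $\cW(c,\lambda)$, where $c$ and $\lambda$ are given by \eqref{cl} with $x=\chi(N)$.
\end{Theorem}

We rescale $W^3$ to a field $W^\perp$ satisfying
\begin{equation}\label{norm}
W^\perp_{(5)}W^\perp=\nu,\qquad\nu=\frac{c}{24\lambda\psi_0}.
\end{equation}
Because of the above automorphism, the rescaled algebra is defined over $F$. Let $\cW_F$ be its tensor product with a Heisenberg algebra with $J_{(1)}J=\psi_0$. Its character is $\prod_{n\geq1}(1-q^n)^{-n}$, the generating function of plane partitions. It is generated by $J$ and
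\begin{equation}\label{TW}
T=T^\perp+\frac{J_{-1}J}{2\psi_0},\qquad W=W^\perp+\frac{J_{-1}T^\perp}{\psi_0}+\frac{J_{-1}^2J}{6\psi_0^2}.
\end{equation}
All these data are symmetric in $h_1,h_2,h_3$. The conformal vector $T$ has central charge $(x^3+\sigma_2x)/\sigma_3$, and we have
\begin{equation}\label{rel}
\begin{gathered}
L_1J=L_1W=0,\qquad J_1W=T,\qquad J_2W=J_3W=0,\\
W_{(5)}W=-\frac{x(x^2+\sigma_2)(x^2+4\sigma_2)}{24\sigma_3}-\frac{x^2}8.
\end{gathered}
\end{equation}

Let $(J',T',W')$ and $(J'',T'',W'')$ be commuting triples of fields with these properties for the parameters $x'$ and $x''$. We set $K=x'J''-x''J'$ and
\begin{equation}\label{cop}
\begin{aligned}
\Delta(J)&=J'+J'',\qquad\Delta(T)=T'+T''-\frac12\partial K,\\
\Delta(W)&=W'+W''-\frac14\partial(x'T''-x''T')+\frac{\sigma_3}4\big(J'\,\partial J''-J''\,\partial J'\big)+\frac{x'-x''}{24}\partial^2K.
\end{aligned}
\end{equation}
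A direct computation shows that this operation is associative, and that the new triple has the level, the central charge and the relations \eqref{rel} for $x=x'+x''$.

One free boson, with $T^\perp=W^\perp=0$, gives such a triple for $x=h_3$. By iteration, we obtain a triple for $x=rh_3$ in $r$ free bosons. For generic $h$, it lies in the Miura image of the principal $W$-algebra $Y_{(0,0,r)}[h]$. Indeed, this image is an intersection of conditions on adjacent pairs of bosons \cite{FF}. By associativity it suffices to consider $r=2$, where $W^\perp=0$ because there is no primary vector of weight three commuting with $J$. By Theorem~\ref{thmCL}, we obtain a homomorphism
\begin{equation}\label{principal}
\cW_F|_{x=rh_3}\to Y_{(0,0,r)}[h]\qquad(r\geq3),
\end{equation}
which respects the triples and is bijective in weights at most $r$. Consequently, an identity in a fixed weight of $\cW_F$ holds if it holds in $Y_{(0,0,r)}[h]$ for all large $r$.

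We apply this to the parabolic inductions $Y_{(0,0,r'+r'')}[h]\subset Y_{(0,0,r')}[h]\otimes Y_{(0,0,r'')}[h]$. We find that \eqref{cop} defines a coassociative homomorphism
\begin{equation}\label{copF}
\Delta\colon\cW_F|_{x=x'+x''}\to\cW_F|_{x=x'}\otimes\cW_F|_{x=x''}
\end{equation}
over $\C(h_1,h_2,x',x'')$.

\section{The affine Yangian and plane partitions}

The action of the affine Yangian of $\gl(1)$ is generated by $J_{\pm1}$ and
\begin{equation*}
H=W_0+\frac{\sigma_3}2\sum_{m>0}mJ_{-m}J_m+\frac x2L_0.
\end{equation*}
Its Cartan subalgebra is generated by the coefficients of
\begin{equation}\label{psi}
\psi(u)=1+\sigma_3\sum_{j\geq0}[J_1,(\ad H)^jJ_{-1}]u^{-j-1}.
\end{equation}
On vacuum modules, \eqref{cop} gives the coproduct for the affine Yangian, composed with a shift of the second factor:
\begin{equation}\label{copH}
\Delta(H)=H'+H''+x'L_0''+\sigma_3\sum_{m>0}mJ'_mJ''_{-m}.
\end{equation}
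We set $\varphi(u)=\prod_{i=1}^3(u+h_i)/(u-h_i)$.

\begin{Theorem}[\cite{SV}, \cite{MO}; see also \cite{T}]\label{thmSV}
On the Fock space of $r$ bosons $J^{(i)}$ of level $-h_3/\sigma_3$, let $J=\sum_iJ^{(i)}$ and
\begin{equation*}
H=\sum_i(H^{(i)}+a_iL_0^{(i)})+\sigma_3\sum_{i<j}\sum_{m>0}mJ^{(i)}_mJ^{(j)}_{-m}.
\end{equation*}
For generic parameters, there exists a basis indexed by $r$-tuples of partitions, in which $J_{-1}$ adds one cell and $J_1$ removes one cell. If the cell $\square=(m,n)\in\Z_{\geq0}^2$ of the $i$-th partition is given the weight $\chi(\square)=a_i+mh_1+nh_2$, then $H$ and $\psi(u)$ act diagonally by
\begin{equation*}
\sum_\square\chi(\square)\qquad\text{and}\qquad\prod_i\frac{u-a_i-h_3}{u-a_i}\prod_\square\varphi(u-\chi(\square)).
\end{equation*}
\end{Theorem}

By \eqref{copH}, the values $a_i=(i-1)h_3$ give our operator $H$ on $Y_{(0,0,r)}[h]$. The first product then equals $(u-x)/u$. Operator identities which are polynomial in the $a_i$ survive this specialization, and they pass to $\cW_F$ by \eqref{principal}. In particular, the coefficients of $\psi(u)$ commute on $\cW_F$. Since $\log\varphi(u)=2\sigma_3u^{-3}+\cdots$, we can define operators $D_m$ recursively by
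\begin{equation*}
\psi(u)=\frac{u-x}u\exp\Big(\sum_{m\geq0}D_m\frac{(-\partial_u)^m}{m!}\log\varphi(u)\Big).
\end{equation*}
They are polynomials in $H$ and $J_{\pm1}$ over $\C[h_1,h_2,x,\sigma_3^{-1}]$. In Theorem~\ref{thmSV}, the corresponding operators act by $\sum_\square\chi(\square)^m$. Thus, on $\cW_F$, we have $D_m|0\rangle=0$, $D_1=H$ and
\begin{equation}\label{D}
[D_m,J_{-1}]=(\ad H)^mJ_{-1},\qquad[D_m,J_1]=-(-\ad H)^mJ_1.
\end{equation}

The next theorem identifies $\cW_F$ with the MacMahon module of \cite{FJMM,P}. We include a proof, since we need the precise zeros of the matrix entries. A \emph{diagonal} is a class of boxes modulo $(1,1,1)$. For irrational $h$, the number $\chi(\square)$ determines the diagonal of $\square$. A plane partition meets each diagonal in an initial segment. It is therefore determined by the multiset of the numbers $\chi(\square)$, and hence by their power sums.

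\begin{Theorem}\label{Mac}
The space $\cW_F$ has a basis $\{v_\pi\}$ indexed by plane partitions, such that $v_\pi$ has weight $|\pi|$ and
\begin{equation*}
D_mv_\pi=\sum_{\square\in\pi}\chi(\square)^mv_\pi,\quad J_{-1}v_\pi=\sum_{\square}E^+_{\pi,\square}v_{\pi+\square},\quad J_1v_\pi=\sum_{\square}E^-_{\pi-\square,\square}v_{\pi-\square}.
\end{equation*}
The last two sums run over addable and removable boxes, respectively. Moreover,
\begin{equation}\label{EE}
E^+_{\pi,\square}E^-_{\pi,\square}=(\chi(\square)-x)\,\rho_{\pi,\square},
\end{equation}
where $\rho_{\pi,\square}$ is a ratio of products of nonzero elements of $\Z h_1+\Z h_2$.
\end{Theorem}
\begin{proof}
Let $\square$ be addable to $\pi$. We first show that $Q_\pi(u)=u^{-1}\prod_{\square'\in\pi}\varphi(u-\chi(\square'))$ has a simple pole at $\chi(\square)$. Let $e_i$ be the unit vectors, and let $\min$ denote the smallest coordinate. The diagonals of $\square-e_i$ and $\square+e_i$ contain $\min(\square-e_i)+1$ and $\min(\square+e_i)$ boxes of $\pi$. If exactly $s$ coordinates of $\square$ are minimal, the order of the pole is
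\begin{equation*}
\delta_{s,3}+\sum_i\big(\min(\square-e_i)+1-\min(\square+e_i)\big)=\delta_{s,3}+3-s-\delta_{s,1}=1.
\end{equation*}
We also note that the diagonal of $\square$ contains no removable box of $\pi$.

Suppose that the eigenbasis has been constructed in weights at most $n$. By \eqref{D}, a matrix entry of $J_{\pm1}$ between two basis vectors vanishes unless their multisets differ by one element. So in these weights $J_{\pm1}$ has the stated form. Let $|\pi|=n$ and $Hv_\pi=\eta v_\pi$. Taking the coefficient of $v_\pi$ in \eqref{psi}, we obtain
\begin{equation}\label{res}
(u-x)Q_\pi(u)=1+\sigma_3\big\langle v_\pi^*,J_1(u-H+\eta)^{-1}J_{-1}v_\pi\big\rangle-\sigma_3\sum_{\square'\text{ removable}}\frac{E^+_{\pi-\square',\square'}E^-_{\pi-\square',\square'}}{u-\chi(\square')}.
\end{equation}
The pole at $\chi(\square)$ must come from the middle term. Hence $F[H]J_{-1}v_\pi$ contains an eigenvector of $H$ with the eigenvalue $\eta+\chi(\square)$. By \eqref{D}, it is a joint eigenvector with the eigenvalues attached to $\pi+\square$. Thus every plane partition of size $n+1$ occurs, and the character of $\cW_F$ shows that we have obtained a basis. Finally, the residue of \eqref{res} gives \eqref{EE}, with $\rho_{\pi,\square}=\sigma_3^{-1}\Res_{u=\chi(\square)}Q_\pi(u)$.
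\end{proof}

\section{A homomorphism from the $\cW_{1+\infty}$-algebra to corner vertex algebras}

Let us fix an irrational $h^0$ and a box $N$, and set $x^0=\sum_iN_ih^0_i$. Let $\cO$ be the completed local ring of the space with coordinates $(h_1,h_2,x)$ at $(h^0,x^0)$. Let $\mathfrak m$ be its maximal ideal and $\widehat F$ its field of fractions.

\begin{Definition}
Let $\cW_\cO$ be the vertex $\cO$-subalgebra of $\cW_F\otimes\widehat F$ generated by $J,T,W$. We set $\cW[h^0,x^0]=\cW_\cO/\mathfrak m\cW_\cO$.
\end{Definition}

\begin{Theorem}\label{Main}
The algebra $\cW[h^0,x^0]$ has a basis of joint eigenvectors $v_\pi$ indexed by all plane partitions. Its nonzero proper ideals are
\begin{equation*}
I_M=\bigoplus_{\pi\ni M}\C v_\pi,
\end{equation*}
where $M$ runs over the diagonal of $N$. For each such $M$, there exists an isomorphism
\begin{equation*}
\cW[h^0,x^0]/I_M\cong Y_M[h^0]
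\end{equation*}
which preserves $J$ and $T$.
\end{Theorem}

\begin{proof}[The proof of Theorems \ref{A} and \ref{B}]
Theorem~\ref{B} is immediate from Theorem~\ref{Main}. Since $c$, $\lambda$ and $\psi_0$ are symmetric in $h$, a permutation $s$ induces an isomorphism $\cW[h^0,x^0]\cong\cW[sh^0,x^0]$ which fixes $J,T,W$. The ideal $I_N$ is the unique ideal of lowest weight $d(N)$, and $d(sN)=d(N)$. Hence $I_N$ is sent to $I_{sN}$, which proves Theorem~\ref{A}.
\end{proof}

We now prove Theorem~\ref{Main}. Since $\cW[h^0,x^0]$ is symmetric, we may assume $l=N_3-N_2\geq0$. We set $t_0=N_2-N_1$. The formulas $\Psi=-h_2/h_1$ and \eqref{x} define a homomorphism $R\to\cO$, and $\varpi=t-t_0$ is a prime element of $\cO$. The vertex algebra $\cC_\cO=\cC\otimes_R\cO$ contains the fields $J$ and $T$ of Section 2. We will show that $\cC_\cO=\cW_\cO$.

\begin{Lemma}\label{generic}
Over an extension of $F$ of degree at most two, $\cC$ is isomorphic to $\cW_F$ by an isomorphism preserving $J$ and $T$.
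\end{Lemma}
\begin{proof}
Over $F$, the algebra $\cC$ is the tensor product of the Heisenberg algebra and its commutant. By the character, the commutant has a primary vector of weight three, unique up to a scalar. Let us specialize to $t=a$ with $a$ large and $h$ generic. By Theorems~\ref{family} and \ref{thmCL}, the fiber of $\cC$ is isomorphic to that of $\cW_F$ in all weights below $(a+1)(l+a+1)$.

Thus the primary vector has nonzero norm. After adjoining a square root, we normalize it by \eqref{norm}. This defines a linear map from $\cW_F$ on PBW monomials. In any fixed weights, this map is bijective and compatible with the products at $t=a$ for all large $a$, and for both signs of the square root. Hence it is an isomorphism.
\end{proof}

\begin{Lemma}\label{integral}
The isomorphism in Lemma~\ref{generic} can be chosen over $\widehat F$ in such a way that $W\in\cC_\cO$.
\end{Lemma}
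\begin{proof}
We have to find a primary vector $W^\perp$ of weight three, commuting with $J$ and satisfying \eqref{norm}, for which the vector $W$ of \eqref{TW} lies in $\cC_\cO$.

\emph{The case $(l,t_0)\neq(0,0)$.} Here $\psi_0$ is a unit. Hence $\cC_\cO$ is the tensor product of the Heisenberg algebra and its commutant $\cC'$, which has ranks $0,1,2$ in weights $1,2,3$. By \eqref{x} and \eqref{cl}, the element $c$ is a unit times $\varpi$ for $(l,t_0)=(0,-1),(1,0)$, and a unit otherwise. Similarly, $\lambda^{-1}$ is a unit times $\varpi$ for $(l,t_0)=(0,-2),(2,0)$, and a unit otherwise. We call these four pairs exceptional.

Since $T^\perp_{(3)}T^\perp=c/2$ is square-free, $T^\perp$ generates $\cC'_2$. As $L_1\partial T^\perp=4T^\perp$, we have
\begin{equation*}
\cC'_3=\cO\,\partial T^\perp\oplus\cO w
\end{equation*}
with $w$ primary. Let us set $\nu'=w_{(5)}w$. The vectors $w$, $J_{-1}T^\perp$, $\partial T^\perp$, $J_{-1}^2J$, $\partial(J_{-1}J)$ and $\partial^2J$ form an orthogonal basis in weight three. So $G$ is a unit times $c^2\nu'$. By Lemma~\ref{Gram}, $\nu'$ is a unit if the pair is not exceptional, and it is a unit or a unit times $\varpi$ if the pair is exceptional.

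For an exceptional pair, let $M$ be the smallest box on the diagonal of $N$. By the proof of Theorem~\ref{family}, in weights at most three, $Y_M[h^0]$ is spanned by the Heisenberg descendants of the vacuum if $c\in\mathfrak m$, and by the Heisenberg and Virasoro descendants otherwise. Thus $w$ maps to zero in $Y_M[h^0]$, and $\nu'\in\mathfrak m$.

In every case $\nu/\nu'$ is a unit of $\cO$, so it has a square root in $\cO$. We take $W^\perp=(\nu/\nu')^{1/2}w$.

\emph{The case $(l,t_0)=(0,0)$.} Here $\psi_0$ is a unit times $t$, and $\nu$ is a unit times $t^{-1}$. The operator $J_1$ commutes with the currents of $\g$. Hence it acts on $\cC\cong\Hom(\mathbf 1,\cS)$ as a unit times the first mode of the free field current $j=\beta\cdot\gamma$, where the dot denotes contraction. Up to signs, the operator $j_1$ acts by
\begin{gather*}
\beta_{-5/2}\cdot\gamma_{-1/2}|0\rangle\mapsto\beta_{-3/2}\cdot\gamma_{-1/2}|0\rangle,\qquad\beta_{-1/2}\cdot\gamma_{-5/2}|0\rangle\mapsto\beta_{-1/2}\cdot\gamma_{-3/2}|0\rangle,\\
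j_{-1}\,\beta_{-3/2}\cdot\gamma_{-1/2}|0\rangle\mapsto j_{-1}j\pmod t.
\end{gather*}
By Nakayama's lemma, $J_1$ maps the weight three part of $\cC_\cO$ onto the weight two part. We choose a preimage of $T$, and let $w\in\cC_\cO$ be its quasi-primary component. Over $\widehat F$, the kernel of $J_1$ in weight three is spanned by $\partial^2J$, $\partial T^\perp$ and the primary vector. Therefore
\begin{equation*}
w=w^\perp+\frac{J_{-1}T^\perp}{\psi_0}+\frac{J_{-1}^2J}{6\psi_0^2},
\end{equation*}
where $w^\perp$ is primary and commutes with $J$. In particular, $t^2w^\perp\in\cC_\cO$.

The specialization to $V=0$ kills all positive weights, so $w_{(5)}w\in t\cO$. The norm in \eqref{rel} also lies in $t\cO$. Subtracting the two, we obtain
\begin{equation*}
w^\perp_{(5)}w^\perp\in\nu+t\cO=\nu(1+t^2\cO).
\end{equation*}
Thus $W^\perp=(1+t^2\xi)w^\perp$ satisfies \eqref{norm} for some $\xi\in\cO$. Then $W=w+\xi t^2w^\perp$ lies in $\cC_\cO$.
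\end{proof}

\begin{proof}[The proof of Theorem~\ref{Main}]
By Lemma~\ref{integral}, we have $\cW_\cO\subset\cC_\cO\subset\cW_F\otimes\widehat F$. Both subalgebras are stable under $J_{\pm1}$, $H$ and $D_m$. Since $h^0$ is irrational, the joint eigenvalues in Theorem~\ref{Mac} remain distinct modulo $\mathfrak m$. So in each weight, the projections to the eigenlines are polynomials in the $D_m$ over $\cO$. After rescaling the basis, we have
\begin{equation*}
\cC_\cO=\bigoplus_\pi\cO v_\pi,\qquad E^\pm_{\pi,\square}\in\cO.
\end{equation*}
The rescaling does not affect \eqref{EE}, and $\rho_{\pi,\square}$ is a unit of $\cO$.

Let $M^0,M^1,\dots$ be the boxes on the diagonal of $N$, in increasing order. If $\square$ is not on this diagonal, then $\chi(\square)-x$ is a unit, so both $E^\pm_{\pi,\square}$ are units. On the other hand, $\chi(M^j)-x=h_1\varpi$ is prime. Hence
\begin{equation}\label{one}
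\text{exactly one of $E^+_{\pi,M^j}$ and $E^-_{\pi,M^j}$ is a unit.}
\end{equation}

Let $\Pi_j$ be the set of plane partitions which contain exactly $j$ boxes of the diagonal. Its smallest element is empty for $j=0$, and is the cuboid with $d(M^{j-1})$ boxes for $j>0$. Every element of $\Pi_j$ is obtained from the smallest one by successively adding boxes outside the diagonal. It follows that each ideal of $\overline\cC=\cC_\cO/\mathfrak m\cC_\cO$ is spanned by the $v_\pi$ with $\pi$ in a union of some of the sets $\Pi_j$.

We apply this to the kernels in Theorem~\ref{family}. Since $K_{M^j}$ has lowest weight $d(M^j)$, it involves $\Pi_{j+1}$ and none of $\Pi_0,\dots,\Pi_j$. Since the kernels are nested, it also involves all $\Pi_i$ with $i>j+1$. Thus $K_{M^j}$ is spanned by the $v_\pi$ with $M^j\in\pi$.

This ideal is stable under $J_1$, so $E^-_{\pi,M^j}\in\mathfrak m$. By \eqref{one}, we conclude that $E^+_{\pi,\square}$ is a unit for \emph{every} $\pi$ and every addable box $\square$. Hence each $v_\pi$ is obtained from the vacuum by applying $J_{-1}$ and the projections, and $\cC_\cO=\cW_\cO$.

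Therefore $\cW[h^0,x^0]=\overline\cC$ and $I_M=K_M$, which gives the required isomorphisms. Finally, since all $E^+_{\pi,\square}$ are units, an ideal involving $\Pi_j$ also involves $\Pi_{j+1}$. So there are no other nonzero proper ideals.
\end{proof}

\section{The coproduct and the parabolic induction for corner vertex algebras}

In this section, we prove Theorem~\ref{C}. We fix an irrational $h$ and write $|N|=N_1+N_2+N_3$. The formulas \eqref{cop} have polynomial coefficients, and $\cW_\cO$ is generated by $J,T,W$. Hence \eqref{copF} specializes to coassociative homomorphisms
\begin{equation}\label{copW}
\Delta\colon\cW[h,\chi(N'+N'')]\to\cW[h,\chi(N')]\otimes\cW[h,\chi(N'')].
\end{equation}

By Theorem~\ref{B}, $Y_{e_i}[h]$ has the character of one free boson. It is therefore the Heisenberg algebra generated by $J$, of level $-h_i/\sigma_3$, and $T^\perp=W^\perp=0$ in it. For any ordered decomposition $N=e_{i_1}+\cdots+e_{i_r}$, the iterated coproduct gives
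\begin{equation*}
\mu\colon\cW[h,\chi(N)]\to B=Y_{e_{i_1}}[h]\otimes\cdots\otimes Y_{e_{i_r}}[h].
\end{equation*}

We determine the kernel of $\mu$ by comparing sizes. We say that a graded space has \emph{growth} $r$ if the logarithm of the dimension of its part of weight at most $n$ equals $\pi\sqrt{2rn/3}+o(\sqrt n)$. A vertex algebra freely generated by $r$ even fields of positive integer weights has growth $r$.

\begin{Lemma}\label{growth}
The algebra $Y_M[h]$ has growth $|M|$.
\end{Lemma}
\begin{proof}
A plane partition avoids $M$ if and only if it lies in the union of the three slabs $\{\square\mid\square_i<M_i\}$. Cutting it into $|M|$ ordinary partitions gives the upper bound.

For the lower bound, we take three plane partitions, one in each slab, and form their union. By MacMahon's formula, such triples have the generating function $\prod_{i=1}^3\prod_{j=1}^{M_i}\prod_{m\geq j}(1-q^m)^{-1}$, which has growth $|M|$. The union determines the triple outside the pairwise intersections of the slabs, and these intersections consist of finitely many rays. So, on triples of total size at most $n$, the fibers of this map have size bounded by a polynomial in $n$.
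\end{proof}

\begin{Theorem}\label{Miura}
The kernel of $\mu$ is $I_N$. Thus $\mu$ induces an embedding $Y_N[h]\hookrightarrow B$.
\end{Theorem}
\begin{proof}
Let $k_s$ be the level of the $s$-th boson $J^{(s)}$. We identify $B$ with the ring of differential polynomials in the $J^{(s)}$. For $v\in B$, let $\bar v$ be the polynomial obtained by setting all derivatives to zero. By Wick's theorem, we have
\begin{equation*}
\overline{v_{(1)}v'}=\sum_sk_s\frac{\partial\bar v}{\partial J^{(s)}}\frac{\partial\bar v'}{\partial J^{(s)}}.
\end{equation*}
Let us set $p_m=\sum_sk_s(J^{(s)}/k_s)^m$. By \eqref{TW} and \eqref{cop}, the images of $J,T,W$ give $p_1$, $p_2/2$ and $p_3/6$. If $\bar v=p_m$, then $\overline{\mu(W)_{(1)}v}=\frac m2p_{m+1}$. So the image of $\mu$ contains fields of weights $1,\dots,r$ which give $p_1,\dots,p_r$.

The Jacobian of these polynomials is a nonzero multiple of a Vandermonde determinant. Hence they and all their derivatives are algebraically independent. Filtering $B$ by the number of derivatives, we see that the PBW monomials in these $r$ fields are linearly independent. Since $B$ itself has growth $r$, the image of $\mu$ has growth $r=|N|$.

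By Theorem~\ref{Main}, the image is either $\cW[h,\chi(N)]$ or $Y_M[h]$ for some $M$ on the diagonal of $N$. By Lemma~\ref{growth}, the only possibility is $M=N$.
\end{proof}

\begin{proof}[The proof of Theorem~\ref{C}]
We compose \eqref{copW} with the projection to $Y_{N'}[h]\otimes Y_{N''}[h]$. By Theorem~\ref{Miura}, this tensor product embeds into $|N'|+|N''|$ free bosons. By coassociativity, the composite is the map $\mu$ for $N'+N''$. Hence the kernel is $I_{N'+N''}$, and we obtain the required embedding. Its coassociativity is inherited from \eqref{copW}.
\end{proof}

\end{document}
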